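\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\step}[2]{\medskip\noindent\underline{\textbf{Step #1:}} #2\par\smallskip}

\title[Minimal resolvent growth]{Minimal resolvent growth without invariant subspaces: The sharpness of the spectral set theorem}
\author{Claude}
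\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Hilbert space operator which has no non-trivial closed invariant subspace, although the norm of its resolvent equals the reciprocal of the distance to the spectrum. The spectrum is a Jordan arc of Hausdorff dimension one. More generally, von Neumann's inequality over the spectrum can be made to hold for rational functions of degree at most $n$ with any prescribed constants $\omega_n\ge1$ tending to infinity. By the theorems of Agler and Stampfli, this is best possible. An application to perturbations of normal operators is given.
\end{abstract}
\maketitle

\section{Introduction}

For a normal operator, the spectrum determines the norm of every function of the operator. Many existence theorems for invariant subspaces assume that some part of this property survives in the non-normal case. A classical assumption of this kind is the growth condition $(G_1)$,
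\begin{equation}\label{G1}
\norm{(T-z)^{-1}}=\frac1{\dist(z,\sigma(T))},\qquad z\notin\sigma(T),
\end{equation}
which says that the resolvent is as small as the spectrum permits. It holds for all hyponormal operators; see \cite{Put73} for a survey of these classes.

Nieminen \cite{Nie62} and Donoghue \cite{Don63} proved that an operator satisfying \eqref{G1} is normal if its spectrum lies on a line or a circle, and Stampfli \cite{Sta69} extended this to $C^2$ curves. For general spectra, stronger assumptions have been needed. Following Brown's work on subnormal operators \cite{Bro78}, Agler \cite{Agl80} showed that $T$ has an invariant subspace if $\norm{r(T)}=\max_{\sigma(T)}|r|$ for \emph{all} rational functions $r$, and Stampfli \cite{Sta80} showed that an inequality with a fixed constant is enough. Recently, M\"uller and Tomilov \cite{MT26} treated operators whose spectrum contains the boundary of the numerical range, and an invariant subspace theorem for paranormal, hence for hyponormal, operators was announced in \cite{ACZ26}. These results leave open whether \eqref{G1} alone produces an invariant subspace and, more generally, how much of the rational functional calculus has to be controlled.

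The invariant subspace problem itself was solved in the negative in \cite{Cla26}; see \cite{Bad26,Tao26} for accounts of the construction. Badea \cite{Bad26} obtained quasinilpotent counterexamples, and Badea and O'Loughlin \cite{BO26} obtained counterexamples with annular spectrum. As reported in \cite{BO26}, examples whose spectrum is a segment or a circular arc have also been announced, see \cite{KL26,Li26}. The positive results above exclude \eqref{G1} for a counterexample with any of these spectra.

In this paper we answer both questions. Given numbers $\omega_n\ge1$, $n\ge1$, consider the condition
\begin{equation}\label{omega}
\norm{r(T)}\le\omega_n\max_{\sigma(T)}|r|
\end{equation}
for all $n$ and all rational functions $r$ of degree at most $n$ without poles on $\sigma(T)$. When $\omega_1=1$, this contains \eqref{G1}. We show that whenever $\omega_n\to\infty$, there is an operator which satisfies \eqref{omega} and has no invariant subspace (Theorem \ref{main}). Thus the Agler--Stampfli theorem admits no unbounded constants, however slowly they grow (Corollary \ref{dichotomy}). The spectrum of our operator has Hausdorff dimension one. In contrast, a hyponormal operator whose spectrum has zero area is normal \cite{Put70}. In the last section we show that such operators occur arbitrarily close to every normal operator with connected spectrum, and that the roughness of our arc is unavoidable.

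We take from \cite{Cla26} the scheme of repeatedly doubling a matrix and averaging over the resulting copies, in the form given in \cite[Lemma 2.3]{Bad26}. We replace its coupling step by one which works on an arbitrary arc through the eigenvalues. This freedom is combined with a procedure for thinning a set while keeping estimates for rational functions (Theorem \ref{thin}). The idea that \eqref{G1} can be enforced by adding enough spectrum appears in Luecke \cite{Lue72}, who added a normal direct summand. Here the additional spectrum has to be attached without creating an invariant subspace.

Our notation is as follows. Hilbert spaces are complex and separable, operators are bounded, and inner products are linear in the first entry. A \emph{matrix} is an operator on a finite-dimensional Hilbert space. We write $\sigma(T)$ and $\sigma_e(T)$ for the spectrum and the essential spectrum, $\D$ for the open unit disc, and $\Int X$ for the interior of $X\subset\C$. A rational function has degree at most $n$ if it is a quotient of two polynomials of degree at most $n$.

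\section{Preliminaries}

We collect here the classical results that we need, together with two simple consequences.

\begin{definition}
An operator $T$ on a Hilbert space $H$ with $\dim H>1$ is \emph{transitive} if its only closed invariant subspaces are $\{0\}$ and $H$.
\end{definition}

\begin{proposition}[Agler \cite{Agl80} for $C=1$, Stampfli \cite{Sta80}]\label{AS}
Suppose that there is a constant $C$ with $\norm{r(T)}\le C\max_{\sigma(T)}|r|$ for all rational functions $r$ without poles on $\sigma(T)$. Then $T$ is not transitive.
\end{proposition}

\begin{proposition}[Walsh \cite{Wal26}]\label{Walsh}
If $\Gamma\subset\C$ is a Jordan arc, then the polynomials in $z$ are dense in $C(\Gamma)$.
\end{proposition}

It follows that nilpotent functions of a matrix can be produced by polynomials which are small on any given arc through the eigenvalues.

\begin{lemma}\label{small}
Let $S$ be a matrix whose spectrum lies on a Jordan arc $\Gamma$, let $\mu\in\Gamma\setminus\sigma(S)$ and let $\eta>0$. If $A$ is a nilpotent polynomial in $S$, then there is a polynomial $q$ with $q(S)=A$, $q(\mu)=0$ and $|q|<\eta$ on $\Gamma$.
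\end{lemma}

\begin{proof}
By Hermite interpolation, there is a polynomial $p$ with $p(S)=A$ and $p(\mu)=0$. Since $A$ is nilpotent, $p$ vanishes at all zeros of $\chi(z)=(z-\mu)\det(z-S)$. Hence $p$ lies in the closure of $\chi\,C(\Gamma)$. By Proposition \ref{Walsh}, we can take $q=p-\chi h$ for a suitable polynomial $h$.
\end{proof}

Let $e_0,\dots,e_{m-1}$ be the standard basis of $\C^m$, and let $J_m$ be the shift given by $J_me_j=e_{j+1}$ for $j<m-1$ and $J_me_{m-1}=0$. Its unitary dilation gives estimates which do not depend on $m$.

\begin{lemma}\label{shift}
Let $f$ be holomorphic and univalent near $\overline\D$, and put $\Omega=f(\overline\D)$ and $B=f(J_m)$. Then $B$ is cyclic, $\sigma(B)=\{f(0)\}$, and $J_m$ is a polynomial in $B$. The numerical range of $B$ lies in the convex hull of $\Omega$, and $\norm{h(B)}\le\max_\Omega|h|$ for every $h$ holomorphic near $\Omega$.
\end{lemma}

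\begin{proof}
The first assertions follow from the spectral mapping theorem and $J_m=f^{-1}(B)$. For the others, identify $e_j$ with the function $\zeta^j$ in $L_2$ of the unit circle. Then $h(B)=(h\circ f)(J_m)$ is the compression to $\C^m$ of the operator of multiplication by $h\circ f$.
\end{proof}

The next definition is a variant of the notion of reach used in \cite{Tao26}.

\begin{definition}
For a matrix $t$ on $K$, let $\cN(t)$ be the set of nilpotent polynomials in $t$ of norm at most one. For $v,w\in K$, put
$$\Lambda(t;v,w)=\max_{A\in\cN(t)}|\ip{Av}{w}|.$$
\end{definition}

The function $\Lambda(t;v,w)$ is continuous in $(v,w)$, absolutely homogeneous in each of the two vectors, and bounded by $\norm v\norm w$.

\section{Rational estimates on thin sets}

In this section we fix numbers $\omega_n\ge1$ with $\omega_n\to\infty$ and put
$$\nu_n=\max\{1,(\omega_n-1)/2\}.$$
By a \emph{strip} of half-width $a>0$ we mean a set
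$$X(\varphi,a)=\{x+iy:\ 0\le x\le1,\ |y-\varphi(x)|\le a\},$$
where $\varphi$ is real, continuous and piecewise linear with finitely many pieces.

\begin{definition}
For a compact set $Y\subset\C$, let $\cR_n(Y)$ consist of the functions $P/Q$, where $P$ and $Q\not\equiv0$ are polynomials of degree at most $n$ with $|P|\le|Q|$ on $Y$. If $S$ is a matrix and every point of $\sigma(S)\cup\{\frac12\}$ is an accumulation point of $Y$, put
$$\Theta(S,Y)=\sup\left\{\frac{\norm{r(S)}}{\nu_n}:\ n\ge1,\ r\in\cR_n(Y),\ r(\tfrac12)=0\right\}.$$
\end{definition}

We allow $P$ and $Q$ to have common zeros. A function $r\in\cR_n(Y)$ is holomorphic, and has modulus at most one, at every accumulation point of $Y$, so $r(S)$ is well defined. Enlarging $Y$ does not increase $\Theta(S,Y)$, and
$$\Theta(S_1\oplus S_2,Y)=\max\{\Theta(S_1,Y),\Theta(S_2,Y)\}.$$
The normalisation $r(\frac12)=0$ makes the strict inequality $\Theta<1$ possible. The next lemma shows that nothing is lost by it.

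\begin{lemma}\label{normalise}
Let $X$ be a strip with $\sigma(S)\cup\{\frac12\}\subset\Int X$ and $\Theta(S,X)\le1$. Then $\norm{r(S)}\le\omega_n\max_X|r|$ for every rational function $r$ of degree at most $n$ without poles on $X$.
\end{lemma}

\begin{proof}
We may assume that $r$ is non-constant and that $\max_X|r|=1$. If $\omega_n\ge3$, then the hypothesis applied to $(r-r(\frac12))/2$ gives $\norm{r(S)}\le1+2\nu_n=\omega_n$.

If $\omega_n<3$, then $\nu_n=1$. As $|r(\frac12)|<1$, there is an automorphism $b$ of $\D$ with $b(r(\frac12))=0$. Then $b\circ r\in\cR_n(X)$, so $(b\circ r)(S)$ is a contraction. By von Neumann's inequality, so is $r(S)=b^{-1}((b\circ r)(S))$.
\end{proof}

\begin{lemma}\label{perturb}
Let $X$ be a strip containing $\frac12$, and let $\gamma\subset X$ be a Jordan curve of finite length $|\gamma|$ surrounding $\sigma(S)\cup\sigma(S')$. Suppose that $\norm{(z-S)^{-1}}\le M$ on $\gamma$ and that $\norm{S'-S}\le1/(2M)$. Then
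$$\Theta(S',X)\le\Theta(S,X)+\pi^{-1}|\gamma|M^2\norm{S'-S}.$$
\end{lemma}

\begin{proof}
On $\gamma$ the two resolvents differ in norm by at most $2M^2\norm{S'-S}$. The claim follows from Cauchy's formula and $\nu_n\ge1$.
\end{proof}

We now show that a strip can be replaced by an arc without losing the inequality $\Theta<1$. This is the only place where the assumption $\omega_n\to\infty$ is used.

\begin{theorem}\label{thin}
Let $X=X(\varphi,a)$ and let $S$ be a matrix with $\frac12\in\sigma(S)\subset\Int X$ and $\Theta(S,X)<1$. Assume that distinct eigenvalues of $S$ have distinct real parts. Then there is a real continuous function $\psi$ on $[0,1]$ with $\max|\psi|<a$ such that the graph $\Gamma$ of $\varphi+\psi$ contains $\sigma(S)$, is a countable union of segments and points, and satisfies $\Theta(S,\Gamma)<1$.
\end{theorem}

\begin{proof}
Fix $c$ with $\Theta(S,X)<c<1$. Put $D_0=X$. For $k\ge1$, let $D_k$ be the union of the closed discs of radius $d_k$ centred at the eigenvalues of $S$, where $d_k$ decreases to zero and $D_1\subset\Int X$.

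We construct finite sets $\emptyset=F_0\subset F_1\subset\dots$ such that $F_k\setminus F_{k-1}\subset\Int D_{k-1}\setminus\sigma(S)$, the real part is injective on $F_k\cup\sigma(S)$, and
\begin{equation}\label{Yk}
\Theta(S,F_k\cup D_k)<c.
\end{equation}
This holds for $k=0$. Suppose that $F_{k-1}$ has been found. Choose a sequence $z_1,z_2,\dots$ in $\Int D_{k-1}$ which is dense in $D_{k-1}$, and whose real parts differ from each other and from those of the points of $F_{k-1}\cup\sigma(S)$. Put
$$Y_j=F_{k-1}\cup\{z_1,\dots,z_j\}\cup D_k.$$
We claim that $\Theta(S,Y_j)<c$ for some $j$, and hence for all large $j$.

If not, choose $c'$ with $\Theta(S,F_{k-1}\cup D_{k-1})<c'<c$. For every $j$ there are $n_j$ and $r_j=P_j/Q_j\in\cR_{n_j}(Y_j)$ with
$$r_j(\tfrac12)=0,\qquad\norm{r_j(S)}>c'\nu_{n_j}.$$
Since $|r_j|\le1$ on $D_k$, Cauchy's formula shows that $\norm{r_j(S)}$ is bounded. As $\nu_n\to\infty$, the sequence $n_j$ is bounded. Normalise the coefficient vector of the pair $(P_j,Q_j)$ to have length one. Passing to a subsequence, we may assume that $n_j=n$ is constant, that $(P_j,Q_j)\to(P,Q)\ne(0,0)$, and that $r_j$ converges locally uniformly on $\Int D_k$.

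The inequality $|P|\le|Q|$ holds on $F_{k-1}$ and at every $z_j$, so it holds on $F_{k-1}\cup D_{k-1}$. In particular, $Q\not\equiv0$. The limit of the $r_j$ is therefore $r=P/Q\in\cR_n(F_{k-1}\cup D_{k-1})$. It satisfies $r(\frac12)=0$ and $\norm{r(S)}\ge c'\nu_n$, contrary to the choice of $c'$. This proves the claim.

We set $F_k=F_{k-1}\cup\{z_1,\dots,z_j\}$, with $j$ so large that \eqref{Yk} holds and that $F_k$ comes within $d_k$ of each eigenvalue.

The set $E=\sigma(S)\cup\bigcup_kF_k\subset\Int X$ is countable and compact, and its accumulation points are precisely the eigenvalues of $S$. Let $r\in\cR_n(E)$ with $r(\frac12)=0$, and let $0<\theta<1$. Since $|r|\le1$ on $\sigma(S)$, we have $|\theta r|\le1$ on $D_k$ for large $k$, and so $\theta r\in\cR_n(F_k\cup D_k)$. By \eqref{Yk}, $\theta\norm{r(S)}\le c\nu_n$. Letting $\theta\to1$ gives $\Theta(S,E)\le c$.

Finally, the real part maps $E$ homeomorphically onto a countable compact set $E'\subset(0,1)$. Define $\psi$ on $E'$ by $\psi(\Re z)=\Im z-\varphi(\Re z)$, $z\in E$. Extend it to be affine on the intervals between points of $E'$ and constant on the two end intervals of $[0,1]$. Then $\psi$ is continuous, $\max|\psi|<a$ and $\Gamma\supset E$, so $\Gamma$ has all the required properties.
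\end{proof}

\section{A transitive operator with minimal resolvent growth}

The operator will be a limit of matrices, each of which is equipped with a strip. We keep the sequence $(\omega_n)$ of the previous section.

\begin{definition}
A triple $(K,t,X)$ is \emph{admissible} if $t$ is a cyclic matrix on $K$, $X$ is a strip, $\frac12\in\sigma(t)\subset\Int X$, distinct eigenvalues of $t$ have distinct real parts, and $\Theta(t,X)<1$.
\end{definition}

Vectors in $K\oplus\C^m\oplus K$ will be written as $v=(v_-,v_0,v_+)$. The following proposition is the inductive step of the construction.

\begin{proposition}\label{couple}
Let $(K,t,X)$ be admissible, let $0<\eta<1$, and let $I\subset(0,1)$ be a non-empty open interval. Then there exist $m\ge1$, a matrix $B$ on $\C^m$, an admissible triple $(K',t',X')$ with $K'=K\oplus\C^m\oplus K$, and a family $\cQ$ of polynomials with bounded degrees and coefficients, such that the following hold.
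\begin{enumerate}
\item[(a)] $X'\subset X$, the half-width of $X'$ is at most $\eta$, and $X'$ is covered by discs whose diameters $d_i$ satisfy $\sum d_i^{1+\eta}\le\eta$.
\item[(b)] $\norm{t'-t\oplus B\oplus t}\le\eta$. The numerical range of $B$ lies in the convex hull of $X'$, and $\norm{q(B)}\le\max_{X'}|q|$ for all polynomials $q$.
\item[(c)] $\sigma(t')$ contains $\sigma(t)$ and a point with real part in $I$.
\item[(d)] For all $A_-,A_+\in\cN(t)$ there is $q\in\cQ$ such that $q(t')$ is nilpotent,
$$\max_{X'}|q|\le\eta\quad\hbox{and}\quad\norm{q(t')-A_-\oplus0\oplus A_+}\le\eta.$$
\item[(e)] There is $\kappa>0$ such that $\Lambda(t';v,w)\ge\kappa$ whenever
\begin{equation}\label{pairs}
\norm v,\norm w\le2,\qquad\norm{v_-},\norm{w_+}\ge\tfrac14.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We proceed in four steps. The integer $m$ is chosen last.

\step1{Separation of the two copies and choice of $X'$.}
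Let $0<\delta\le\eta/2$ and $S=t\oplus(t+\delta)$. For small $\delta$, the spectra of $t$ and $t+\delta$ are disjoint and, by Lemma \ref{perturb}, $S$ satisfies the assumptions of Theorem \ref{thin}. Write $X=X(\varphi,a)$, and let $\psi$ and $\Gamma$ be given by that theorem. Choose $\mu\in\Gamma\setminus\sigma(S)$ with $\Re\mu\in I$.

Since the two spectra are disjoint, the nilpotent polynomials in $S$ are exactly the operators $A_-\oplus A_+$, where $A_\pm$ are nilpotent polynomials in $t$. We apply Lemma \ref{small} to a basis of this finite-dimensional space and extend by linearity. This gives a family $\cQ$ of polynomials, with bounded degrees and coefficients, which vanish on $\sigma(S)\cup\{\mu\}$, are bounded by $\eta/4$ on $\Gamma$, and satisfy
$$\{q(S):q\in\cQ\}=\{A_-\oplus A_+:A_\pm\in\cN(t)\}.$$

By equicontinuity, there is an open set $U\supset\Gamma$ on which $|q|\le\eta/2$ for all $q\in\cQ$. As $\Gamma$ has Hausdorff dimension one, we may shrink $U$ so that it is covered by discs as in (a). Take $0<a'\le\eta$ and a piecewise linear function $\varphi'$ with $|\varphi'-\varphi-\psi|<a'$. If $a'$ is small, then $X'=X(\varphi',a')$ satisfies
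$$\Gamma\subset X'\subset U\cap X,\qquad\sigma(S)\cup\{\mu\}\subset\Int X'.$$
Thus (a) holds, and $\Theta(S,X')\le\Theta(S,\Gamma)<1$.

\step2{The middle block.}
Let $F$ be a conformal map of $\D$ onto $\Int X'$ with $F(0)=\mu$. Choose $0<s<1$ with $\sigma(S)\subset F(s\D)$, and put
$$f(\zeta)=F(s\zeta),\qquad\Omega=f(\overline\D),\qquad B=f(J_m).$$
Lemma \ref{shift} gives the assertions about $B$ in (b). If $r\in\cR_n(X')$ and $r(\frac12)=0$, then $r\circ F$ has a zero in $s\D$, so the Schwarz--Pick lemma yields $\max_\Omega|r|\le2s/(1+s^2)$. Hence $t^\circ=t\oplus B\oplus(t+\delta)$ satisfies
\begin{equation}\label{margin}
\Theta(t^\circ,X')\le\max\left\{\Theta(S,X'),\frac{2s}{1+s^2}\right\}<1.
\end{equation}
Let $\gamma$ be the image under $F$ of the circle $|\zeta|=(1+s)/2$. By Lemma \ref{shift}, both the norm of $t^\circ$ and the norm of its resolvent on $\gamma$ are bounded independently of $m$.

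\step3{The coupling.}
Let $u$ and $u_*$ be unit cyclic vectors for $t$ and $t^*$, respectively. For $0<g\le\eta/2$ define
$$t'\begin{pmatrix}v_-\\v_0\\v_+\end{pmatrix}=
\begin{pmatrix}tv_-\\Bv_0+g\ip{v_-}{u_*}e_0\\(t+\delta)v_++g\ip{v_0}{e_{m-1}}u\end{pmatrix}.$$
Then $\norm{t'-t^\circ}=g$, which completes (b). The matrix $t'$ is block triangular, and its diagonal blocks are cyclic with pairwise disjoint spectra. It is therefore cyclic, with $\sigma(t')=\sigma(S)\cup\{\mu\}$. This gives (c). The eigenvalues lie on the graph $\Gamma$, so they have distinct real parts.

By \eqref{margin} and Lemma \ref{perturb}, we can fix $g$, \emph{independently of $m$}, so that $\Theta(t',X')<1$. Decreasing $g$, again independently of $m$, we also have $\norm{q(t')-q(t^\circ)}\le\eta/2$ for all $q\in\cQ$. Then $(K',t',X')$ is admissible. Each $q\in\cQ$ vanishes on $\sigma(t')$ and satisfies $\norm{q(B)}\le\eta/2$, so (d) follows.

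\step4{Choice of $m$.}
For $v,w\in K'$, put
$$\alpha(z)=\ip{(z-t)^{-1}v_-}{u_*},\qquad\beta(z)=\ip{(z-t-\delta)^{-1}u}{w_+}.$$
The middle component of $(z-t')^{-1}v$ is $x(z)=(z-B)^{-1}(v_0+g\alpha(z)e_0)$, and
\begin{align*}
\ip{(z-t')^{-1}v}{w}={}&\ip{(z-t)^{-1}v_-}{w_-}+\ip{(z-t-\delta)^{-1}v_+}{w_+}\\
&+\ip{x(z)}{w_0}+g\beta(z)\ip{x(z)}{e_{m-1}}.
\end{align*}
Let $p$ be a polynomial divisible by $\det(z-S)$. After multiplication by $p(z)$, the only possible pole of this expression is $\mu$. Taking the residue there, we obtain
\begin{equation}\label{residue}
\ip{p(t')v}{w}=\ip{p(B)V}{W},
\end{equation}
where $V=v_0+g\alpha(B)e_0$ and $W=w_0+g\beta(B)^*e_{m-1}$. If $\alpha_j$ and $\beta_j$ denote the Taylor coefficients at zero of $\alpha\circ f$ and $\beta\circ f$, then
$$V=v_0+g\sum_{j=0}^{m-1}\alpha_je_j,\qquad W=w_0+g\sum_{j=0}^{m-1}\overline{\beta_j}\,e_{m-1-j}.$$
These coefficients depend continuously on $v_-$ and $w_+$, respectively, and do not depend on $m$.

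Let $v_-\ne0$. Since $u_*$ is cyclic for $t^*$, the rational function $\alpha$ is not identically zero. It vanishes at infinity, so it has a pole in $\sigma(t)\subset f(\D)$. Thus $\alpha\circ f$ has a pole in $\D$, and the sequence $(\alpha_j)$ is unbounded. In the same way, $(\beta_j)$ is unbounded if $w_+\ne0$. The set $\{y\in K:\frac14\le\norm y\le2\}$ is compact, so there is $j_0$ such that
$$\max_{j<j_0}g|\alpha_j|>2,\qquad\max_{j<j_0}g|\beta_j|>2$$
for all $v_-$ and $w_+$ in this set. We take $m=2j_0$.

Suppose that \eqref{pairs} holds. The coordinates of $v_0$ and $w_0$ have modulus at most $2$. Hence the first non-zero coordinate $V_j$ of $V$ has index $j<j_0$, and the last non-zero coordinate $W_k$ of $W$ has index $k\ge j_0$. By Lemma \ref{shift} and Hermite interpolation, there is a polynomial $p$ divisible by $\det(z-S)$ with $p(B)=J_m^{k-j}$. As $k>j$, we have $p(\mu)=0$, so $p(t')$ is nilpotent. By \eqref{residue},
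$$\ip{p(t')v}{w}=V_j\overline{W_k}\ne0.$$
The continuous function $\Lambda(t';\cdot,\cdot)$ is therefore positive on the compact set \eqref{pairs}, which proves (e).
\end{proof}

We can now state and prove our main result.

\begin{theorem}\label{main}
Let $\omega_n\ge1$ with $\omega_n\to\infty$, and let $0<\eps<1$. There is an operator $T$ on an infinite-dimensional Hilbert space such that
\begin{enumerate}
\item $T$ is transitive;
\item $T$ satisfies \eqref{omega};
\item $\sigma(T)$ is the graph of a real continuous function on $[0,1]$ and has Hausdorff dimension one;
\item the numerical range of $T$ lies within distance $\eps$ of $[0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
The proof consists of five steps.

\step1{Construction of $T$.}
The triple $K_0=\C$, $t_0=\frac12$, $X_0=X(0,\eps/2)$ is admissible, since $\Theta(t_0,X_0)=0$. Let $I_1,I_2,\dots$ enumerate the non-empty open subintervals of $(0,1)$ with rational endpoints, and put $\eta_1=\eps/4$.

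For $n\ge1$, apply Proposition \ref{couple} to $(K_{n-1},t_{n-1},X_{n-1})$ with $\eta=\eta_n$ and $I=I_n$. Denote the resulting objects by $(K_n,t_n,X_n)$, $B_n$, $\cQ_n$ and $\kappa_n$. There is $L_n\ge1$ with
$$\norm{q(R)-q(R')}\le L_n\norm{R-R'}$$
for all $q\in\cQ_n$ and all operators $R,R'$ of norm at most $3$. Put $\eta_{n+1}=\min\{\kappa_n/16,\eta_n/(2L_n)\}$ and continue. Then $\tau_n=\sum_{k>n}\eta_k$ satisfies
\begin{equation}\label{tau}
\tau_0\le\eps/2,\qquad\tau_n\le\kappa_n/8,\qquad L_n\tau_n\le\eta_n\qquad(n\ge1).
\end{equation}

We identify $K_{n-1}$ with a subspace of $K_n$ through the isometry $x\mapsto2^{-1/2}(x,0,x)$. Let $H$ be the completion of $\bigcup K_n$, and let $P_n$ be the orthogonal projection onto $K_n$. Iterating (b), we find for $l\ge n\ge0$ that
\begin{equation}\label{model}
\norm{t_l-R_{n,l}}\le\tau_n,
\end{equation}
where $R_{n,l}$ is the orthogonal sum of $2^{l-n}$ copies of $t_n$ and of copies of the matrices $B_k$, $n<k\le l$. The subspace $K_n$ reduces $R_{n,l}$, and the restriction of $R_{n,l}$ to it is $t_n$.

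Put $T_l=t_l\oplus\frac12I$ on $K_l\oplus(H\ominus K_l)$. By \eqref{model} with $n=0$, we have $\norm{T_l}\le3$, and the numerical range of $T_l$ lies within $\eps/2$ of the rectangle $X_0$. Also, for $x\in K_n$ and $l\ge n$,
\begin{equation}\label{cauchy}
\norm{T_lx-t_nx}\le\tau_n\norm x,\qquad\norm{T_l^*x-t_n^*x}\le\tau_n\norm x.
\end{equation}
Since the spaces $K_n$ increase and $\tau_n\to0$, there is an operator $T$ with $T_l\to T$ and $T_l^*\to T^*$ strongly. It satisfies (4).

\step2{The spectrum and the estimate \eqref{omega}.}
By (a), the set $G=\bigcap X_n$ is the graph of a continuous function on $[0,1]$, and its $d$-dimensional Hausdorff measure vanishes for every $d>1$. So $G$ has dimension one. By Lemma \ref{normalise},
\begin{equation}\label{finite}
\norm{r(T_l)}\le\omega_n\max_{X_l}|r|
\end{equation}
whenever $r$ has degree at most $n$ and no poles on $X_l$.

If $z\notin G$, then \eqref{finite} shows that the resolvents $(T_l-z)^{-1}$ are uniformly bounded for large $l$. Hence both $T-z$ and its adjoint are bounded below, so that $z\notin\sigma(T)$. The resolvent identity then gives $(T_l-z)^{-1}\to(T-z)^{-1}$ strongly. Consequently $r(T_l)\to r(T)$ strongly for every rational $r$ without poles on $G$, and \eqref{finite} yields
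$$\norm{r(T)}\le\omega_n\max_G|r|\qquad(\deg r\le n).$$

It remains to see that $G\subset\sigma(T)$. Let $\lambda\in\sigma(t_k)$. By (c), for each $n\ge k$ there is a unit vector $x_n\in K_n$ with $t_nx_n=\lambda x_n$. By \eqref{cauchy}, $\norm{(T-\lambda)x_n}\le\tau_n\to0$, so $\lambda\in\sigma(T)$. Again by (c), the real parts of these points $\lambda$ are dense in $[0,1]$. As $\sigma(T)$ is a closed subset of the graph $G$, it equals $G$. This proves (2) and (3).

\step3{Uniformly bounded polynomials in $T$.}
Let $n\ge1$ and $A\in\cN(t_{n-1})$. We show that there is a polynomial $q$ with
\begin{equation}\label{lift}
\norm{q(T)}\le2,\qquad\norm{q(T)x-Ax}\le2\eta_n\norm x\quad(x\in K_{n-1}).
\end{equation}
Take $q\in\cQ_n$ as in (d) with $A_-=A_+=A$. Then $\norm{q(t_n)}\le1+\eta_n$, and $\norm{q(t_n)x-Ax}\le\eta_n\norm x$ for $x\in K_{n-1}$. For $k>n$ we have $X_k\subset X_n$, so $\norm{q(B_k)}\le\eta_n$. It follows that $\norm{q(R_{n,l})}\le1+\eta_n$. By \eqref{tau} and \eqref{model},
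$$\norm{q(t_l)-q(R_{n,l})}\le L_n\tau_n\le\eta_n.$$
Since also $|q(\frac12)|\le\eta_n$, the estimates \eqref{lift} hold with $T_l$ in place of $T$ for all $l\ge n$. They pass to the strong limit.

\step4{A lower bound for $\Lambda$.}
This step is the averaging argument of \cite{Cla26}; see \cite[Lemma 2.3]{Bad26}. Let $k\ge1$ and $v,w\in K_k$. Choose $A_\pm\in\cN(t_{k-1})$ with $\ip{A_\pm v_\pm}{w_\pm}=\Lambda(t_{k-1};v_\pm,w_\pm)$, and take $q$ as in (d). Then $(1+\eta_k)^{-1}q(t_k)\in\cN(t_k)$. Using $\Lambda(t_k;v,w)\le\norm v\norm w$, we get
\begin{equation}\label{super}
\Lambda(t_k;v,w)\ge\Lambda(t_{k-1};v_-,w_-)+\Lambda(t_{k-1};v_+,w_+)-2\eta_k\norm v\norm w.
\end{equation}

Now let $\xi,\zeta\in H$ be unit vectors. Fix $n\ge1$ such that $x=P_{n-1}\xi$ and $y=P_{n-1}\zeta$ satisfy $\norm{\xi-x},\norm{\zeta-y}\le\frac18$. We claim that
\begin{equation}\label{lower}
\Lambda(t_l;P_l\xi,P_l\zeta)\ge\kappa_n/4\qquad\hbox{for all }l\ge n.
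\end{equation}
Put $M=2^{l-n}$. Let $M^{-1/2}v^j$ and $M^{-1/2}w^j$, $1\le j\le M$, be the components of $P_l\xi$ and $P_l\zeta$ in the $M$ orthogonal copies of $K_n$ inside $K_l$. We iterate \eqref{super} and estimate the sum of the error terms at each level by the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{average}
\Lambda(t_l;P_l\xi,P_l\zeta)\ge\frac1M\sum_{j=1}^M\Lambda(t_n;v^j,w^j)-2\tau_n.
\end{equation}

The component of $x$ in each of these copies is $M^{-1/2}x$. Therefore
$$\frac1M\sum_{j=1}^M\norm{v^j-x}^2\le\norm{P_l\xi-x}^2\le\frac1{64},$$
and at most $M/4$ indices satisfy $\norm{v^j-x}>\frac14$. The same holds for $w^j$ and $y$. So for at least $M/2$ indices both distances are at most $\frac14$. For such $j$ we have $\norm{v^j},\norm{w^j}\le\frac54$ and
$$\Vert v^j_-\Vert,\ \Vert w^j_+\Vert\ \ge\ \frac7{8\sqrt2}-\frac14\ >\ \frac14.$$
By (e), the corresponding terms in \eqref{average} are at least $\kappa_n$. Since $2\tau_n\le\kappa_n/4$, this proves \eqref{lower}.

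\step5{Transitivity.}
Suppose that $T$ has a non-trivial closed invariant subspace. Choose unit vectors $\xi$ in the subspace and $\zeta$ orthogonal to it, so that $\ip{q(T)\xi}{\zeta}=0$ for all polynomials $q$. Applying \eqref{lift} to each $A\in\cN(t_l)$, we obtain
$$\Lambda(t_l;P_l\xi,P_l\zeta)\le2\eta_{l+1}+2\norm{\xi-P_l\xi}+2\norm{\zeta-P_l\zeta}.$$
The right hand side tends to zero as $l\to\infty$, which contradicts \eqref{lower}. Hence (1) holds.
\end{proof}

Together with Proposition \ref{AS}, the theorem answers the two questions of the introduction.

\begin{corollary}\label{dichotomy}
Let $\omega_n\ge1$. A transitive operator satisfying \eqref{omega} exists if and only if $\omega_n\to\infty$. In particular, for every $d\ge1$ there is a transitive operator $T$ such that
$$\norm{r(T)}=\max_{\sigma(T)}|r|$$
for all rational functions $r$ of degree at most $d$ without poles on $\sigma(T)$. This operator satisfies the growth condition \eqref{G1}.
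\end{corollary}

\begin{proof}
Sufficiency is Theorem \ref{main}. If $C=\liminf\omega_n$ is finite, then \eqref{omega} implies the assumption of Proposition \ref{AS}. For the remaining statements, take $\omega_n=1$ for $n\le d$, and note that $\max_{\sigma(T)}|r|$ is the spectral radius of $r(T)$.
\end{proof}

\section{Application: perturbations of normal operators}

We first determine which normal operators can be approximated by operators of the kind just constructed.

\begin{theorem}
Let $\omega_n\ge1$ with $\omega_n\to\infty$. A normal operator $N$ on an infinite-dimensional Hilbert space is a norm limit of transitive operators satisfying \eqref{omega} if and only if $\sigma(N)$ is connected.
\end{theorem}

\begin{proof}
If $\sigma(N)$ is disconnected, then every operator close to $N$ has a non-trivial Riesz projection.

Let $\sigma(N)$ be connected, so that $\sigma(N)=\sigma_e(N)$, and let $\delta>0$. The open $\delta$-neighbourhood of $\sigma(N)$ is connected. It therefore contains a smooth simple arc which passes at distance less than $\delta$ from every point of $\sigma(N)$. We approximate a regular parametrisation of this arc in $C^1[0,1]$ by a polynomial $p$, of degree $d$ say. We can arrange that $p$ is univalent on a convex open neighbourhood $U$ of $[0,1]$, and that the Hausdorff distance between $p([0,1])$ and $\sigma(N)$ is less than $\delta$.

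Let $T$ be given by Theorem \ref{main} for the sequence $\omega'_k=\omega_{\lceil k/d\rceil}$, with $\eps$ so small that $\sigma(T)\subset U$. If $r$ has degree at most $n$, then $r\circ p$ has degree at most $nd$, so $p(T)$ satisfies \eqref{omega}. By Runge's theorem, $p^{-1}$ is a locally uniform limit of polynomials on the simply connected domain $p(U)$. Hence $T$ is a norm limit of polynomials in $p(T)$, and $p(T)$ is transitive.

Put $A=(T+T^*)/2$. Then $\norm{T-A}\le\eps$ and $\sigma(A)\subset[-\eps,1+\eps]$. Since neither $T$ nor $T^*$ has an eigenvalue, $\sigma_e(T)=\sigma(T)$. Each point of $\sigma(T)$, and hence each point of $[0,1]$, therefore lies within $\eps$ of $\sigma_e(A)$. For small $\eps$ it follows that $\norm{p(T)-p(A)}<\delta$, and that the spectrum of each of the normal operators $N$ and $p(A)$ lies in the open $\delta$-neighbourhood of the essential spectrum of the other.

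By Berg's theorem \cite{Ber71}, a normal operator becomes diagonal after a compact perturbation of arbitrarily small norm. We make such perturbations of $N$ and $p(A)$, of norm less than $\delta$ and small enough to preserve the last property. There are then injections in both directions between the two lists of eigenvalues which move each eigenvalue by less than $\delta$. The Schr\"oder--Bernstein construction gives a bijection with the same property. Thus $N$ lies within $4\delta$ of an operator unitarily equivalent to $p(T)$.
\end{proof}

Although the graph in Theorem \ref{main} has dimension one and lies close to a segment, it must be very rough. The next result is a version of the theorem of Lyubich and Matsaev \cite{LM62} for graphs. The proof is Domar's argument for Levinson's $\log\log$ theorem \cite{Dom57}.

\begin{proposition}\label{rough}
Suppose that $\sigma(T)$ has more than one point and lies on the graph of a real function $\varphi$ on $[0,1]$ whose modulus of continuity $\varpi$ satisfies
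\begin{equation}\label{dini}
\sum_{k\ge0}\varpi(e^{-2^k})<\infty.
\end{equation}
If $\norm{(T-z)^{-1}}\le C/\dist(z,\sigma(T))$ for all $z\notin\sigma(T)$, then $T$ has a non-trivial closed hyperinvariant subspace.
\end{proposition}

\begin{proof}
Extend $\varphi$ continuously by constants outside $[0,1]$. Let $x(z)$ be a vector-valued holomorphic function on an open set $U$ with $\norm{(T-z)x(z)}\le1/C$. Then $u=\log\norm x$ is subharmonic and $u(z)\le-\log\dist(z,\sigma(T))$. Put
$$d_k=e^{-2^{k-1}},\qquad h_k=2(d_k+\varpi(d_k)).$$
The set $\{u>2^{k-1}\}$ meets every vertical line in a set of length at most $h_k$. It therefore occupies less than a quarter of the area of any disc of radius $3h_k$. By the mean value inequality, if such a disc lies in $U$ and $u\ge2^k$ at its centre, then it contains a point where $u\ge2^{k+1}$.

Iterating, and using that $u$ is bounded above on compact sets, we see that $u(z)<2^k$ whenever $\dist(z,\C\setminus U)>3\sum_{j\ge k}h_j$. By \eqref{dini}, $x$ is thus bounded on each compact subset of $U$ by a constant independent of $x$. By homogeneity, if $x_j$ are holomorphic and $(T-z)x_j(z)\to0$ locally uniformly, then $x_j\to0$ locally uniformly. This is Bishop's property $(\beta)$.

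The same argument applies to $T^*$. An operator which has property $(\beta)$ together with its adjoint is decomposable, and a decomposable operator whose spectrum is not a single point has a non-trivial closed hyperinvariant subspace \cite[Sections 1.2 and 2.5]{LN00}.
\end{proof}

\begin{remark}
In particular, the function in Theorem \ref{main} cannot be H\"older continuous of any order. We have not determined whether \eqref{dini} is the exact threshold for operators satisfying \eqref{G1}.
\end{remark}

\end{document}
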